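\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\overline{\mathcal{M}}}
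\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\nak}{\mathfrak{a}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title[Hodge integrals on Fano threefolds]{Hodge integrals on Fano threefolds and integrality of membrane indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14N35; Secondary 14J45, 14J28, 14C05}
\keywords{Hodge integrals, Gopakumar--Vafa invariants, Calabi--Yau fivefolds, membrane indices, Minkowski numbers, stable pairs}

\begin{abstract}
We prove a Gopakumar--Vafa formula, in all genera and degrees, for the Hodge integrals that make up the equivariant Gromov--Witten theory of the Calabi--Yau fivefold $K_X\times\CC$, where $X$ is any Fano threefold.
This settles the membrane index conjecture of Brini and Schuler for these fivefolds with their fibrewise circle action, and does so with integer coefficients.
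As a corollary, the denominators of the genus $g\ge2$ integrals divide the Minkowski number $T_{2g-2}$, whatever the degree, and integrals of different genera satisfy Kummer congruences.

We also show that the correspondence between these integrals and the $K$-theoretic stable pairs invariants of Nekrasov--Okounkov follows from the ordinary relative correspondence.
This proves it for all Fano complete intersections in products of projective spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective threefold over $\CC$ and let $\M_g(X,\beta)$ be the moduli stack of stable maps from connected genus $g$ curves, in a non-zero class $\beta\in H_2(X,\ZZ)/\text{torsion}$.
It has a virtual class of dimension $d_\beta:=-K_X\cdot\beta$.
We write $\pi$ for the universal curve, $f$ for the universal map, and $\EE$ for the Hodge bundle.
This paper is about the \emph{Hodge integrals}
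\[
N_{g,\beta}:=(-1)^{g-1}\int_{[\M_g(X,\beta)]^{\vir}}c(\EE)\,c(-R\pi_*f^*K_X)\in\QQ .
\]

These numbers are the Gromov--Witten invariants of the Calabi--Yau fivefold $Z=K_X\times\CC$.
Indeed, let $\CC^*$ scale the two fibre directions of $Z\to X$ by the characters $\qq$ and $\qq^{-1}$, so that the volume form is preserved, and let $u=c_1(\qq)$.
For $G\in H^4(X,\QQ)$, the localisation formula \cite{GP99} leads to the series
\begin{equation}\label{eqn : def GW}
\GW^G_\beta(u):=\sum_{g\ge0}\int_{[\M_g(X,\beta)]^{\vir}}
\frac{\exp(\pi_*f^*G)}{e\big(R\pi_*f^*(K_X\otimes\qq\,\oplus\,\qq^{-1})\big)}\in\QQ((u)),
\end{equation}
where $e$ is the equivariant Euler class.
The series without insertions is $\GW^0_\beta(u)=\sum_g N_{g,\beta}u^{2g-2}$.

For the moduli spaces of stable curves, Holmes \cite{Hol26} determined the least common denominator of all genus $g$ Hodge integrals.
It is the Minkowski number $T_{2g}$, where
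\[
\nu_p(T_m)=\sum_{i\ge0}\left\lfloor\frac{m}{(p-1)p^i}\right\rfloor\qquad\text{for every prime }p.
\]
He also notes that the same denominators occur in complex $K$-theory, and asks for a proof along those lines.
For stable maps to Calabi--Yau fivefolds, M-theory predicts a $K$-theoretic structure that controls all genera at once.
After removing multiple covers, the genus expansion should be the Chern character of an equivariant index on a moduli space of membranes \cite{NO16, BS24}.

\begin{definition}
The \emph{membrane indices} $\Omega^G_\beta(u)\in\QQ((u))$ are defined by
\[
\GW^G_\beta(u)=\sum_{k\mid\beta}\frac1k\,\Omega^G_{\beta/k}(ku).
\]
Throughout, we write $q^{1/2}:=e^{u/2}$ and $[k]:=q^{k/2}-q^{-k/2}$.
\end{definition}

With $G=0$, the same definition applies to any Calabi--Yau fivefold with a torus action.
The moduli space of membranes has not been constructed, but its existence would have the following numerical consequence.
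It originates in \cite{BS24} and is stated in this form in \cite[Conjecture~A]{Sch26}, see also \cite[Conjecture~B]{HS26}.

\begin{conjecture}[Brini--Schuler, Schuler]\label{conj : membranes}
Let a torus act on a Calabi--Yau fivefold, preserving the volume form.
Then every membrane index is a Laurent polynomial in square roots of characters, with coefficients in $\ZZ[\frac12]$, divided by a product of terms $1-(\text{monomial})$.
\end{conjecture}

Schuler proved the conjecture for torus actions with finitely many fixed points and one-dimensional orbits, assuming that two weights at each fixed point are opposite and that the curves avoid those directions \cite[Theorem~B]{Sch26}.
Further cases with restricted torus actions are treated in \cite{BS24, HS26}.
Beyond these, there are conjectural closed formulas \cite{GPS26} and computer experiments in low genus and degree, including for $K_{\PP^3}\times\CC$ \cite{HS26}.

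When $d_\beta=0$, the conjecture for $Z=K_X\times\CC$ follows from the Gopakumar--Vafa formula.
Its integrality part is due to Ionel--Parker \cite{IP18} and its finiteness part to Doan--Ionel--Walpuski \cite{DIW21}.
Both hold for all closed symplectic six-manifolds, and so apply to algebraic invariants by \cite{LT99}.
We will use them in the following form, where $\mu$ is the M\"obius function.

\begin{theorem}[Ionel--Parker, Doan--Ionel--Walpuski]\label{thm : GV}
Let $W$ be a smooth projective threefold and let $\gamma\ne0$ be a class with $K_W\cdot\gamma=0$. Then
\[
\sum_{r\mid\gamma}\frac{\mu(r)}{r}\sum_{g\ge0}(-r^2u^2)^{g-1}\deg[\M_g(W,\gamma/r)]^{\vir}\ \in\ [1]^{-2}\,\ZZ[q^{\pm1}].
\]
\end{theorem}

When $d_\beta>0$, the curves move in families of virtual dimension $d_\beta$.
The membrane index should then be an $\hat A$-genus rather than a count, and it is no longer a sum of contributions from isolated curves.
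Our main result is that the conjecture nevertheless holds, in a sharp form, for every Fano threefold.

\begin{theorem}\label{thm : main}
Let $X$ be a smooth Fano threefold and let $\beta\neq0$ be an effective class. Then
\[
\Omega^0_\beta\in q^{d_\beta/2}\,\ZZ[q^{\pm1}].
\]
More generally, for every $G\in H^4(X,\ZZ)$ we have $[1]\cdot\Omega^G_\beta\in q^{(d_\beta+1)/2}\,\ZZ[q^{\pm1}]$.
\end{theorem}

Thus, in each degree, finitely many integers determine the integrals $N_{g,\beta}$ for all $g$.
Genus $0$ and genus $1$ integrality for Calabi--Yau fourfolds such as $K_X$ was proposed by Klemm--Pandharipande \cite{KP08}, and Theorem~\ref{thm : main} may be viewed as an all-genus counterpart.
As a first consequence, we obtain a bound on denominators that does not depend on the degree.

\begin{corollary}\label{cor : denominators}
Let $X$ be a smooth Fano threefold, let $\beta\ne0$ be effective, and let $g,g'\ge2$.
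\begin{enumerate}
\item[(i)] The denominator of $N_{g,\beta}$ divides $2^{2g-2}(2g-2)!$, and hence divides $T_{2g-2}$.
\item[(ii)] Let $p$ be an odd prime and $1\le a\le\min(2g-3,2g'-3)$.
If $2g\equiv2g'$ modulo $(p-1)p^{a-1}$, then
\[
(2g-2)!\,N_{g,\beta}\equiv(2g'-2)!\,N_{g',\beta}\pmod{p^a\ZZ_{(p)}}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
The proof of Theorem~\ref{thm : main} uses only an anticanonical K3 surface and a bound on the rank of a lattice.
Theorem~\ref{thm : general} gives the general statement.
It covers infinitely many families beyond the Fano ones, for example the blow-up of $\PP^3$ along any smooth curve on a smooth quartic.
\end{remark}

Finally, we turn to the sheaf-theoretic side.
Let $P_n(X,\beta)$ be the moduli space of stable pairs \cite{PT09}, with universal sheaf $\FF$ and virtual tangent bundle $T^{\vir}$.
Let $\pi$ now be the projection from $P_n(X,\beta)\times X$ and let $\tau_0(G):=\pi_*(\ch_2(\FF)G)$.
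Set
\[
\PT^G_\beta:=(-1)^{d_\beta}q^{-d_\beta/2}\sum_n(-q)^n\int_{[P_n(X,\beta)]^{\vir}}
\hat A(T^{\vir})\exp\Big(\tfrac12c_1\big(R\pi_*(\FF\otimes K_X)-R\pi_*\FF\big)+\tau_0(G)\Big).
\]
By virtual Riemann--Roch \cite{FG10}, $\PT^0_\beta$ is the $K$-theoretic series that Nekrasov--Okounkov \cite{NO16} attach to $X\subset Z$, up to conventions for signs.
For $G=0$, the identity below is the $K$-theoretic maps/pairs correspondence for $(Z,\CC^*)$, conjectured in \cite{BS24} and \cite[Conjecture~A]{HS26}.

\begin{theorem}\label{thm : PT}
Let $X$ be a smooth Fano threefold with a smooth anticanonical divisor $D$, and assume that $(X,D)$ satisfies the relative correspondence of \cite{MNOP06}, recalled in \eqref{eqn : MNOP}.
Then for every $G\in H^4(X,\QQ)$ the series $\PT^G_\beta$ are rational functions of $q^{1/2}$, and
\[
1+\sum_{\beta\ne0}\PT^G_\beta\,Q^\beta=\exp\sum_{\beta\ne0}\GW^G_\beta\,Q^\beta .
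\]
The assumption holds whenever $X$ is a complete intersection in a product of projective spaces.
\end{theorem}

\begin{remark}
Theorem~\ref{thm : main} and Corollary~\ref{cor : denominators} are unconditional and do not use Theorem~\ref{thm : PT}.
For Fano threefolds other than complete intersections, Theorem~\ref{thm : PT} is conditional.
Pardon's theorem \cite{Par23} gives the absolute primary correspondence for them, but not the relative one.
We make no claim about larger tori or about other splittings of $K_X$ into two line bundles.
\end{remark}

\subsection{Proof strategy}

The idea is to write the membrane indices of $Z$ as integer combinations of Gopakumar--Vafa invariants of other threefolds.
Fix an anticanonical K3 surface $i\colon D\hookrightarrow X$.
\begin{enumerate}
\item[(i)] In Section~\ref{sec : reduction}, we express $\GW^G_\beta$ through invariants of $X$ relative to $D$ (Proposition~\ref{prop : fivefold}).
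The boundary condition is a Mukai vector of the form $e^{\xi}(1+\pt)$, where $\xi$ is \emph{any} class with $i_*\xi=G$.
Choosing $\xi$ to be a class $\delta$ with $\delta^2=-2$ cancels the point class, and only $\delta$ survives (Corollary~\ref{cor : root}).
\item[(ii)] In Section~\ref{sec : integrality}, we show that boundary conditions in $H^2(D)$ also compute invariants of blow-ups of $X$ along curves in $D$, in classes to which Theorem~\ref{thm : GV} applies (Proposition~\ref{prop : blow-up}).
The class $\delta$ is in general not algebraic.
We reach it by a substitution in symmetric functions, a deformation of $(X,D)$, and polynomial interpolation.
\end{enumerate}
Corollary~\ref{cor : denominators} is deduced in Section~\ref{sec : cor proof}.
Theorem~\ref{thm : PT} is proved in Section~\ref{sec : PT}, by identifying the boundary condition in (i) with a characteristic class of the Hilbert scheme of points on $D$.

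The degeneration in (i) was used to compare local and relative invariants in \cite{vGGR19, BFGW21, BS24}.
Exchanging blow-ups along the boundary for tangency conditions, as in (ii), is familiar for surfaces from \cite{GPS10, Bou20}.
Integrality of the relative invariants of log Calabi--Yau threefolds is the subject of conjectures by Parker \cite{Par25}.

\subsection{Statement on the use of generative AI}

The arguments and the text of this paper were produced by an AI system.

\section{A reduction using an anticanonical K3 surface}
\label{sec : reduction}

In this section, we express $\GW^G_\beta$ in terms of relative invariants with insertions from $H^2(D)$.

\begin{definition}
A \emph{K3 pair} $(X,D)$ consists of a smooth projective threefold with $H^1(X,\OO_X)=0$ and a smooth K3 surface $D\in|-K_X|$.
We write $i\colon D\to X$ for the inclusion and $\rho$ for the rank of $i^*\colon H^2(X,\QQ)\to H^2(D,\QQ)$.
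\end{definition}

The sequence $0\to K_X\to\OO_X\to\OO_D\to0$ and Serre duality give $H^2(X,\OO_X)=0$.
Every smooth Fano threefold belongs to a K3 pair \cite{Sho79}.
In that case $\rho\le10$ by \cite{MM81}, and $i_*\colon H^2(D,\ZZ)\to H^4(X,\ZZ)$ is surjective by the Lefschetz theorem.

Fix a K3 pair, an ample class $H$ on $X$, and a class $\beta\ne0$ with $d:=d_\beta\ge0$.
For positive integers with $k_1+\dots+k_\ell=d$, consider connected genus $g$ maps to $X$ relative to $D$, with labelled contact points of orders $k_1,\dots,k_\ell$ \cite{Li02}.
Their moduli space has virtual dimension $\ell$.
We write $\langle(k_1,\alpha_1),\dots,(k_\ell,\alpha_\ell)\rangle_{g,\beta}$ for the invariant with $\alpha_j\in H^*(D)$ inserted at the $j$th contact point.
For a sequence $w=(w_1,w_2,\dots)$ in $H^*(D)$, with coefficients in any $\QQ((u))$-algebra, define
\begin{equation}\label{eqn : def F}
F_\beta(u;w):=\sum_{g,\ell\ge0}\frac{(-u^2)^{g-1}(-1)^{d-\ell}u^\ell}{\ell!}\sum_{k_1+\dots+k_\ell=d}
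\big\langle(k_1,w_{k_1}),\dots,(k_\ell,w_{k_\ell})\big\rangle_{g,\beta}.
\end{equation}
This is a polynomial in $w$ over $\QQ((u))$.
It is homogeneous of degree $d$ if $w_k$ is given degree $k$.

\subsection{Preliminary degeneration lemmas}
\label{sec : degeneration}

We set up one degeneration that serves both this section and the next.
Let $\Gamma_1,\dots,\Gamma_m\subset D$ be distinct smooth irreducible curves, where $m\ge0$.
They are allowed to meet.
Blow up $X\times\AA^1$ along $D\times\{0\}$, and let $\mathcal{D}\cong D\times\AA^1$ be the proper transform of $D\times\AA^1$.
Then, for $j=1,\dots,m$ in turn, blow up $\Gamma_j\times\AA^1\subset\mathcal{D}$ and replace $\mathcal{D}$ by its proper transform, which is again isomorphic to $D\times\AA^1$.

The general fibre of the resulting family is the iterated blow-up $X_m$ of $X$ along the $\Gamma_j$, with $X_0=X$.
It meets $\mathcal{D}$ in an anticanonical divisor.
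The special fibre is $X\cup_DY_m$, where $\varpi\colon Y_m\to D$ is a $\PP^1$-bundle away from $\bigcup_j\Gamma_j$.
It has two disjoint sections, $D_\infty=X\cap Y_m$ and $D_0=\mathcal{D}\cap Y_m$, and $K_{Y_m}=-D_0-D_\infty$.

We use the degeneration formula for virtual classes \cite{Li02}, in its version with connected vertices \cite{KLR23}.
It is a sum over connected bipartite graphs.
Each vertex carries a connected relative map to $(X,D)$ or to $(Y_m,D_\infty)$.
Each edge glues two contact points of the same order $k$ along the diagonal of $D$ and contributes a factor $k$.
We call a $Y_m$-vertex of class $\gamma$ \emph{vertical} if $\varpi_*\gamma=0$.

\begin{lemma}\label{lem : horizontal}
Suppose that $H\cdot\Gamma_j>H\cdot\beta$ for all $j$.
Then a graph whose total class pushes forward to $\beta$ contributes zero unless all its $Y_m$-vertices are vertical.
\end{lemma}
\begin{proof}
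Consider a $Y_m$-vertex with $\varpi_*\gamma\ne0$.
We show that its virtual class vanishes.
Let $\sigma$ be a symplectic form on $D$.
For a relative map $f$ with domain $C$, put $\bar f=\varpi\circ f$ and consider
\begin{equation}\label{eqn : cosection}
H^1\big(C,f^*T_{Y_m}(-\log D_\infty)\big)\xrightarrow{\ d\varpi\ }H^1(C,\bar f^*T_D)\xrightarrow{\ \sigma(\,\cdot\,,d\bar f)\ }H^1(C,\omega_C)=\CC .
\end{equation}
The second arrow is the Kiem--Li cosection for maps to $D$, whose kernel supports the intrinsic normal cone \cite{KL13}.
By functoriality of the cone under $f\mapsto\bar f$, the same holds for the composition.
So the virtual class is zero if \eqref{eqn : cosection} is surjective for every $f$.

By Serre duality, \eqref{eqn : cosection} is surjective unless $\sigma(d\varpi(\,\cdot\,),d\bar f)$ vanishes identically on $C$.
Choose a component of $C$ on which $\bar f$ is not constant.
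Its image has degree at most $H\cdot\beta$, so it is none of the $\Gamma_j$.
At a general point of this component, $d\varpi$ is therefore surjective and $d\bar f\ne0$.
Since $\sigma$ is non-degenerate, \eqref{eqn : cosection} is surjective.
\end{proof}

The vertical vertices will be evaluated using the following result \cite[Theorem~5.1]{BP05}.

\begin{lemma}[Bryan--Pandharipande]\label{lem : BP}
Let $c_{h,k}$ be the integral of $e\big(R^1\pi_*f^*(\OO\oplus\OO(-1))\big)$ over the space of genus $h$, degree $k$ relative maps to $(\PP^1,\infty)$ with a single contact point. Then
\[
\sum_{h\ge0}c_{h,k}(-u^2)^h=\frac{(-1)^{k-1}}{k}\cdot\frac{u}{[k]}.
\]
In particular, $c_{0,k}=(-1)^{k-1}/k^2$ and $c_{1,k}=(-1)^{k-1}/24$.
\end{lemma}

\subsection{The fivefold series}

Let $\pt\in H^4(D)$ be the class of a point, so that $c_2(D)=24\,\pt$.

\begin{proposition}\label{prop : fivefold}
Let $\xi\in H^2(D,\QQ)$ and $G=i_*\xi$. Then
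\[
\GW^G_\beta(u)=F_\beta(u;w)\qquad\text{with}\qquad w_k=e^{k\xi}\Big(\frac1k+k\,\pt\Big).
\]
\end{proposition}
\begin{proof}
Use the degeneration above with $m=0$.
Extend $K_X$ by $\OO(-\mathcal{D})$, and extend $G$ by the pushforward of $\xi$ from $\mathcal{D}$.
Both extensions are trivial on the component $X$ of the special fibre.

By the normalisation sequence, the integrand in \eqref{eqn : def GW} splits into the corresponding integrands at the vertices, times a factor $e(\qq\oplus\qq^{-1})=-u^2$ for each edge.
At an $X$-vertex of genus $g$, the integrand is $(-u^2)^{g-1}$ by Mumford's relation $c(\EE)c(\EE^\vee)=1$.

By Lemma~\ref{lem : horizontal}, we only need vertical $Y_0$-vertices.
Consider one of genus $h$ and degree $k>0$, with $s\ge1$ contact points.
Its moduli space is a fibre bundle over $D$, whose fibre is the corresponding space of relative maps to $(\PP^1,\infty)$.
Its virtual class is the fibrewise virtual class, of relative dimension $2h-2+k+s$, capped with
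\[
e(\EE^\vee\otimes T_D)=c_2(D)^h .
\]
Here we used $c_1(D)=0$ and Mumford's relation again.
The integrand at the vertex is
\[
e^{k\xi}\cdot\frac{1}{-u}\cdot e\big(R^1\pi_*f^*\OO(-D_0)\otimes\qq\big)\,e(\EE^\vee\otimes\qq^{-1}).
\]
The last two factors are Euler classes of vector bundles of ranks $k+h-1$ and $h$.
Integrating their product along the fibres gives a homogeneous element of $H^*(D)[u]$ of complex degree
\[
(k+2h-1)-(2h-2+k+s)=1-s.
\]
This element vanishes if $s\ge2$.
If $s=1$, it is a constant, and restriction to one fibre shows that it equals $c_{h,k}$.

Hence every $Y_0$-vertex of a contributing graph is univalent.
The graph is then a star around a single $X$-vertex, which has class $\beta$.
Summing over $h$ and applying Lemma~\ref{lem : BP}, a branch of contact order $k$ inserts the class
\[
k\cdot(-u^2)\cdot\frac{e^{k\xi}}{-u}\big(c_{0,k}+24\,c_{1,k}\,\pt\big)=(-1)^{k-1}u\,e^{k\xi}\Big(\frac1k+k\,\pt\Big)
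\]
at the $X$-vertex.
Summing over stars with $\ell$ labelled branches and dividing by $\ell!$ gives \eqref{eqn : def F}.
\end{proof}

The left-hand side of Proposition~\ref{prop : fivefold} depends only on $i_*\xi$.
The next statement, on which the rest of the proof is built, uses this freedom.

\begin{corollary}\label{cor : root}
If $\delta\in H^2(D,\QQ)$ satisfies $i_*\delta=G$ and $\int_D\delta^2=-2$, then
\[
\GW^G_\beta(u)=F_\beta(u;\delta,\delta,\delta,\dots).
\]
\end{corollary}
\begin{proof}
Taking $\xi=\delta$ gives
\[
w_k=\frac1k+\delta+k\Big(1+\frac12\int_D\delta^2\Big)\pt=\frac1k+\delta .
\]
A relative space with $\ell$ contact points has virtual dimension $\ell$.
In a product of $\ell$ classes of the form $\frac1k+\delta$, the only term of complex degree $\ell$ is the one that takes $\delta$ from every factor.
\end{proof}

\section{Integrality using blow-ups}
\label{sec : integrality}

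In this section, we prove Theorem~\ref{thm : main}.
We keep the notation of Section~\ref{sec : reduction} and remove multiple covers from $F_\beta$ by setting
\[
\Phi_\beta(u;w):=\sum_{r\mid\beta}\frac{\mu(r)}{r}F_{\beta/r}(ru;w_r,w_{2r},w_{3r},\dots).
\]
This polynomial is again homogeneous of degree $d$.
For $\xi\in H^2(D,\QQ)$, we abbreviate
\[
\phi_\beta(\xi):=\Phi_\beta(u;\xi,\xi,\dots),\qquad R:=[1]^{-2}\,\ZZ[q^{\pm1}]\subset\QQ((u)).
\]
In the situation of Corollary~\ref{cor : root}, M\"obius inversion gives
\begin{equation}\label{eqn : Omega is phi}
\Omega^G_\beta=\phi_\beta(\delta).
\end{equation}
We show that $\phi_\beta(\xi)\in q^{d/2}R$ for algebraic $\xi$ in Section~\ref{sec : algebraic}, and for all integral $\xi$ in Section~\ref{sec : transcendental}.

\subsection{Algebraic classes}
\label{sec : algebraic}

Let $E_j$ be the pullback to $X_m$ of the $j$th exceptional divisor.
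For $\mathbf{n}\in\ZZ^m$, there is a unique class $(\beta;\mathbf{n})$ on $X_m$ that pushes forward to $\beta$ and has degree $n_j$ on $E_j$ for all $j$.
Its anticanonical degree is $d-\sum_jn_j$.

\begin{proposition}\label{prop : blow-up}
Suppose that $H\cdot\Gamma_j>H\cdot\beta$ for all $j$. Then
\[
\sum_{n_1+\dots+n_m=d}y_1^{n_1}\cdots y_m^{n_m}\sum_{g\ge0}(-u^2)^{g-1}\deg[\M_g(X_m,(\beta;\mathbf{n}))]^{\vir}=F_\beta(u;w),
\]
where $w_k=\frac{1}{[k]}\sum_{j}y_j^k[\Gamma_j]$.
\end{proposition}
\begin{proof}
Apply the degeneration formula to the family of Section~\ref{sec : degeneration}.
The divisors $E_j$ extend over the family and are disjoint from the component $X$, so the formula keeps track of $\mathbf{n}$.
By Lemma~\ref{lem : horizontal}, all $Y_m$-vertices are vertical.
Each has at least one contact point, since the graph is connected and $\beta\ne0$.

The total degree on $\mathcal{D}$ is $d-\sum_jn_j=0$, and the $X$-vertices do not contribute to it.
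Every irreducible curve in a fibre of $\varpi$ has non-negative degree on the section $D_0$, with equality only if it is disjoint from $D_0$.
Hence the map at each $Y_m$-vertex avoids $D_0$.
In particular, it lies over a point of $\bigcup_j\Gamma_j$.

Since $K_{Y_m}+D_\infty=-D_0$, a $Y_m$-vertex with $s$ contact points has virtual dimension $s$.
Its evaluation map to $D^s$ factors through the diagonal copy of the curve $\bigcup_j\Gamma_j$.
So the pushforward of its virtual class is zero if $s\ge2$.
If $s=1$, the pushforward is a linear combination of the $[\Gamma_j]$.

The coefficient of $[\Gamma_j]$ can be computed over the open part of $\Gamma_j$ that misses the other curves.
There the fibre of $\varpi$ has two components: an exceptional curve, which meets $D_0$, and the proper transform $C'$ of the original fibre, which meets $D_\infty$.
Our maps are covers of $C'$, of degree equal to the contact order $k$.
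We have $E_j\cdot C'=1$ and $E_{j'}\cdot C'=0$ for $j'\ne j$.
The normal bundle of $C'$ is $\OO\oplus\OO(-1)$, with the trivial summand accounting for motion along $\Gamma_j$.
The obstruction bundle along the fibre is thus $R^1\pi_*f^*(\OO\oplus\OO(-1))$, and the coefficient of $[\Gamma_j]$ in genus $h$ is $c_{h,k}$.

As before, the contributing graphs are stars.
By Lemma~\ref{lem : BP}, a branch of contact order $k$ inserts
\[
k\sum_{h\ge0}c_{h,k}(-u^2)^h\sum_jy_j^k[\Gamma_j]=(-1)^{k-1}u\,w_k
\]
at the central vertex, which gives \eqref{eqn : def F}.
\end{proof}

\begin{lemma}\label{lem : algebraic}
If $\xi\in H^2(D,\ZZ)$ is the class of a divisor, then $\phi_\beta(\xi)\in q^{d/2}R$.
\end{lemma}
\begin{proof}
We may assume $H\cdot\beta>0$, since otherwise $\phi_\beta=0$.
Write $\xi=A-B$, where $A$ and $B$ are very ample classes of $H$-degree greater than $H\cdot\beta$.
Let $\Lambda$ be the ring of symmetric functions over $\ZZ$.
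Write $p_k$ and $p'_k$ for the power sums in the two factors of $\Lambda\otimes\Lambda$, and define
\[
\Psi:=\Phi_\beta(u;w)\in\QQ((u))\otimes\Lambda\otimes\Lambda,\qquad w_k=\frac{p_kA+p_k'B}{[k]}.
\]
This element is homogeneous of degree $d$.

\textit{Claim: We have $\Psi\in R\otimes\Lambda\otimes\Lambda$.}

\textit{Proof of Claim.}
Choose $2d$ distinct smooth irreducible curves, with $\Gamma_1,\dots,\Gamma_d\in|A|$ and $\Gamma_{d+1},\dots,\Gamma_{2d}\in|B|$.
Specialise the first factor of $\Lambda\otimes\Lambda$ to the variables $y_1,\dots,y_d$ and the second to $y_{d+1},\dots,y_{2d}$.
Then $w_k$ becomes the class in Proposition~\ref{prop : blow-up}.
Moreover, $w_{rk}$ is obtained from $w_k$ by $u\mapsto ru$ and $y_j\mapsto y_j^r$.
Apply Proposition~\ref{prop : blow-up} to every class $\beta/r$.
It shows that the coefficient of $y_1^{n_1}\cdots y_{2d}^{n_{2d}}$ in $\Psi$ is the series in Theorem~\ref{thm : GV} for $W=X_{2d}$ and $\gamma=(\beta;\mathbf{n})$.
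So it lies in $R$.
A partition of an integer at most $d$ has at most $d$ parts.
Hence every coefficient of $\Psi$ in the basis of products of monomial symmetric functions occurs among these, proving the claim.

\textit{Conclusion.}
Substitute $p_k\mapsto[k]$ and $p'_k\mapsto-[k]$.
This sends every $w_k$ to $A-B=\xi$, so it sends $\Psi$ to $\phi_\beta(\xi)$.
On the two factors of $\Lambda\otimes\Lambda$, it sends the generating series of complete symmetric functions $h_n$ to
\[
\sum_{n\ge0}h_nz^n=\exp\sum_{k\ge1}\frac{p_kz^k}{k}\ \longmapsto\ \left(\frac{1-q^{-1/2}z}{1-q^{1/2}z}\right)^{\pm1}.
\]
Thus $h_n$ is sent into $q^{n/2}\ZZ[q^{\pm1}]$.
The $h_n$ generate $\Lambda$ over $\ZZ$, so the lemma follows from the claim.
\end{proof}

\subsection{Transcendental classes}
\label{sec : transcendental}

Let $L\subset H^2(D,\ZZ)$ be the saturation of $i^*H^2(X,\ZZ)$.
It is an even lattice of signature $(1,\rho-1)$ consisting of $(1,1)$-classes, and $L^\perp\otimes\QQ=\ker i_*$.
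For Fano threefolds, the next lemma also follows from \cite{Bea04}.

\begin{lemma}\label{lem : cone}
If $\rho\le19$, there is a non-empty open cone $\mathcal{U}\subset H^2(D,\RR)$ such that every integral class in $\mathcal{U}$ becomes the class of a divisor on some deformation of the K3 pair $(X,D)$.
\end{lemma}
\begin{proof}
Deformations of $(X,D)$ are unobstructed \cite{Iac15}, with tangent space $H^1(T_X(-\log D))$.
Contraction with a three-form having a simple pole along $D$ gives $T_X(-\log D)\cong\Omega^2_X(\log D)$.
Its residue $\sigma$ gives $T_D\cong\Omega^1_D$.
The Kodaira--Spencer map of $D$ thereby becomes the first arrow of the residue sequence
\[
H^1(\Omega^2_X(\log D))\longrightarrow H^1(\Omega^1_D)\xrightarrow{\ i_*\ }H^2(\Omega_X^2).
\]

Since $\rho<20$, there is a non-zero real $(1,1)$-class $\xi_0$ orthogonal to $L$, and $\int_D\xi_0^2<0$ by the Hodge index theorem.
By exactness, there is a family $(X_s,D_s)$ over a disc whose symplectic forms $\sigma_s$ have derivative $\xi_0$ at $s=0$, modulo $\sigma$.
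The holomorphic function $s\mapsto\int\sigma_s\cup\xi_0$ then has a simple zero at $s=0$.
Hence, for all real $\xi$ near $\xi_0$, the function $s\mapsto\int\sigma_s\cup\xi$ has a zero near $0$.
At that zero, $\xi$ has type $(1,1)$.
Let $\mathcal{U}$ be the cone over such a neighbourhood of $\xi_0$, and apply the Lefschetz theorem on $(1,1)$-classes.

Finally, $H^1(\OO_X)=H^2(\OO_X)=0$ implies that $H$ extends to the $X_s$ and that $D_s$ stays anticanonical.
So the $(X_s,D_s)$ are K3 pairs, and they lie in a connected algebraic family with $(X,D)$.
\end{proof}

\begin{proposition}\label{prop : all classes}
If $\rho\le19$, then $\phi_\beta(\xi)\in q^{d/2}R$ for every $\xi\in H^2(D,\ZZ)$.
\end{proposition}
\begin{proof}
Relative invariants are deformation invariant.
So Lemmas~\ref{lem : algebraic} and~\ref{lem : cone} prove the statement for integral classes in $\mathcal{U}$.
Fix one such class $\eta$, and let $\xi$ be any integral class.
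Then $\xi+n\eta\in\mathcal{U}$ for $n\gg0$.
The function $\psi(n):=\phi_\beta(\xi+n\eta)$ is a polynomial of degree at most $d$, so
\[
\psi(n)=\sum_{j=1}^{d+1}(-1)^{j-1}\binom{d+1}{j}\psi(n+j).
\]
Its values lie in the additive group $q^{d/2}R$ for $n\gg0$.
By descending induction, so does $\psi(0)$.
\end{proof}

It remains to find the class $\delta$.

\begin{lemma}\label{lem : lattice}
If $\rho\le10$, then for every $\xi\in H^2(D,\ZZ)$ there is $\delta\in H^2(D,\ZZ)$ with $\int_D\delta^2=-2$ and $i_*\delta=i_*\xi$ in $H^4(X,\QQ)$.
\end{lemma}
\begin{proof}
Let $U$ be the hyperbolic plane, so that $H^2(D,\ZZ)\cong U^{3}\oplus E_8(-1)^{2}$.
By Nikulin's theorems, an even lattice of signature $(1,\rho-1)$ with $\rho\le10$ embeds primitively in $U^2\oplus E_8(-1)^2$, and its primitive embedding in $U^3\oplus E_8(-1)^2$ is unique up to isometry \cite[Theorems~1.12.4 and~1.14.4]{Nik79}, cf.\ \cite[Corollary~2.9]{Mor84}.
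Hence $L^\perp$ contains a copy of $U$, with standard isotropic basis $e_1,e_2$.
Since $U$ is unimodular, $\xi$ has an integral projection $\xi'$ to $U^\perp$.
The integer $\int_D\xi'^2$ is even, so we may take $\delta=\xi'+e_1-\big(1+\frac12\int_D\xi'^2\big)e_2$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm : general}
Let $(X,D)$ be a K3 pair with $\rho\le10$, let $G\in i_*H^2(D,\ZZ)$, and let $\beta\ne0$.
Then $\Omega^G_\beta\in q^{d_\beta/2}[1]^{-2}\ZZ[q^{\pm1}]$.
If $d_\beta>0$, then moreover
\[
[1]\cdot\Omega^G_\beta\in q^{(d_\beta+1)/2}\ZZ[q^{\pm1}]\qquad\text{and}\qquad\Omega^0_\beta\in q^{d_\beta/2}\ZZ[q^{\pm1}].
\]
\end{theorem}
\begin{proof}
For $d_\beta<0$ all invariants vanish.
Otherwise, choose $\delta$ by Lemma~\ref{lem : lattice}.
The first statement is then \eqref{eqn : Omega is phi} together with Proposition~\ref{prop : all classes}.

If $d_\beta>0$, every term of \eqref{eqn : def F} has $\ell\ge1$, so $\Omega^G_\beta$ has at most a simple pole at $u=0$.
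Its numerator in $\ZZ[q^{\pm1}]$ is therefore divisible by $q-1=q^{1/2}[1]$.
The series $\Omega^0_\beta$ is even in $u$, so it has no pole at all, and its numerator is divisible by $(q-1)^2$.
\end{proof}

Fano threefolds satisfy these hypotheses for all $G\in H^4(X,\ZZ)$, and $d_\beta>0$ for all effective $\beta\neq0$.
This proves Theorem~\ref{thm : main}.

\section{Proof of the denominator corollary}
\label{sec : cor proof}

\begin{proof}[Proof of Corollary~\ref{cor : denominators}]
By Theorem~\ref{thm : main}, we can write $\Omega^0_\beta=\sum_{j\in\frac12\ZZ}n_{j,\beta}\,q^j$ with finitely many non-zero integers $n_{j,\beta}$.
Extracting the coefficient of $u^{2g-2}$ from $\GW^0_\beta$ gives
\[
(2g-2)!\,N_{g,\beta}=\sum_{k\mid\beta}\ \sum_{j\in\frac12\ZZ}n_{j,\beta/k}\,k^{2g-3}j^{2g-2}.
\]
For $g\ge2$, the right-hand side lies in $2^{-(2g-2)}\ZZ$.
By Legendre's formula, $\nu_2(T_m)=m+\nu_2(m!)$ and $\nu_p(T_m)\ge\nu_p(m!)$ for odd $p$.
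So $2^mm!$ divides $T_m$, which proves (i).

For (ii), compare the sums for $g$ and $g'$ term by term.
If $k$ and $j$ are both $p$-adic units, the two terms are congruent modulo $p^a$ by Euler's theorem.
Otherwise both terms are divisible by $p^a$.
\end{proof}

\section{Proof of the stable pairs correspondence}
\label{sec : PT}

In this section, we prove Theorem~\ref{thm : PT}.
Let $D^{[d]}$ be the Hilbert scheme of $d$ points on $D$ and let $\OO^{[d]}$ be its tautological bundle.
We write $\nak_k(\alpha)$ for the Nakajima creation operators and $|0\rangle$ for the vacuum.
Signs are fixed by requiring $\nak_k(1)|0\rangle$ to be the fundamental class of the locus of subschemes supported at a single point.

The space of relative stable pairs has a boundary map $\epsilon\colon P_n(X/D,\beta)\to D^{[d]}$, where $d=d_\beta$ \cite{LW15}.
For a class $\Theta$ on $D^{[d]}$, set
\[
\mathsf{P}_\beta(\Theta):=q^{-d/2}\sum_n(-q)^n\int_{[P_n(X/D,\beta)]^{\vir}}\epsilon^*\Theta .
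\]
The \emph{relative correspondence} of \cite{MNOP06}, in the form \cite[Conjecture~3]{PP17}, asserts that these series are rational in $q^{1/2}$ and that
\begin{equation}\label{eqn : MNOP}
\mathsf{P}_\beta\left(\frac{\nak_{k_1}(\alpha_1)}{k_1}\cdots\frac{\nak_{k_\ell}(\alpha_\ell)}{k_\ell}|0\rangle\right)
=(-u)^\ell\sum_g(-u^2)^{g-1}\big\langle(k_1,\alpha_1),\dots,(k_\ell,\alpha_\ell)\big\rangle^\bullet_{g,\beta}.
\end{equation}
Here $\bullet$ denotes disconnected invariants without contracted connected components.
The variables called $q$ and $iu$ in \cite{PP17} are our $-q$ and $u$.

We need two lemmas.
Let $\FF|_D$ be the derived restriction of the universal sheaf.
A \emph{boundary descendant} is a polynomial $\Theta$ in the classes $\pi_*(\ch_j(\FF|_D)\,\alpha)$ with $\alpha\in H^*(D)$.
Replacing $\FF|_D$ by the structure sheaf of the universal subscheme gives a class $\Theta^{[d]}\in H^*(D^{[d]})$.

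\begin{lemma}\label{lem : PT cap}
For every boundary descendant $\Theta$,
\[
\int_{[P_n(X,\beta)]^{\vir}}\Theta=\int_{[P_n(X/D,\beta)]^{\vir}}\epsilon^*\Theta^{[d]}.
\]
\end{lemma}
\begin{proof}
Apply the degeneration formula for stable pairs \cite{LW15, MPT10} to $X\cup_DY_0$, extending $\Theta$ by restricting the universal sheaf to $\mathcal{D}$.
The pairs on $(Y_0,D_\infty)$ that are pulled back from $D$ form the moduli space in class $k\cdot[\text{fibre}]$ with Euler characteristic $k$.
This space is $D^{[k]}$.
It is smooth of the expected dimension, its boundary map is the identity, and $\Theta$ restricts to $\Theta^{[k]}$ on it.
These spaces contribute exactly the right-hand side.
So it suffices to show that all other moduli spaces of pairs on $(Y_0,D_\infty)$ have virtual class zero.

Let $I^\bullet$ be a stable pair on an expansion $\varpi\colon Y\to D$ of $Y_0$.
The form $\sigma$ is defined on the universal expansion.
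As in \cite[\S3]{MPT10}, it gives a cosection of the obstruction sheaf, induced by
\[
\Ext^2(I^\bullet,I^\bullet)_0\longrightarrow H^3(Y,\omega_Y)=\CC,\qquad v\longmapsto\mathrm{tr}\big(\mathrm{At}(I^\bullet)\circ v\big)\wedge\varpi^*\sigma .
\]
By Serre duality, this is surjective unless $\mathrm{At}(I^\bullet)\wedge\varpi^*\sigma$ vanishes.
On the smooth locus of $\varpi$, the latter class is the Atiyah class of $I^\bullet$ relative to $D$.

Suppose that it vanishes.
Then, on that locus, the cohomology sheaves of $I^\bullet$ admit connections along the fibres of $\varpi$.
These sheaves are the ideal of the support curve and the cokernel of the section.
The cokernel is zero-dimensional and supported in the smooth locus, so it must vanish.
The ideal is preserved by vertical vector fields, so the curve is pulled back from $D$.
Stability then rules out a non-trivial expansion.
Hence the cosection is surjective on all the remaining moduli spaces, and their virtual classes vanish by \cite{KL13}.
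\end{proof}

\begin{lemma}\label{lem : Hilb}
For a K3 surface $D$, we have
\[
\sum_{d\ge0}\hat A(T_{D^{[d]}})^{1/2}\,e^{-c_1(\OO^{[d]})/2}=\exp\left(\sum_{k\ge1}\frac{1}{k^2}\,\nak_k(1+k^2\,\pt)\right)|0\rangle .
\]
\end{lemma}
\begin{proof}
For a surface $S$ with $K_S=0$, the commutation relations of \cite{Leh99, LQW02} express multiplication by the characteristic classes of $\OO^{[d]}$ and $T_{S^{[d]}}$ through Nakajima operators, diagonal classes, and $c_2(S)$.
As in \cite{BNW07}, the left-hand side therefore has the form
\[
\exp\Big(\sum_\lambda\nak_{\lambda_1}\cdots\nak_{\lambda_\ell}\big(\Delta_*f_\lambda(c_2(S))\big)\Big)|0\rangle .
\]
Here $\lambda$ runs over partitions, $\Delta\colon S\to S^\ell$ is the diagonal, and the power series $f_\lambda$ do not depend on $S$.
The same relations hold equivariantly for $S=\CC^2$ with weights $(t,-t)$, where $c_2=-t^2$.
That case determines the $f_\lambda$.

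The equivariant cohomology of the Hilbert schemes of $\CC^2$ is identified with symmetric functions in \cite{Vas01}.
Write $h(\square)$ and $c(\square)$ for hook lengths and contents.
The operator $\nak_k(1)$ is multiplication by $p_k/t$.
The fixed point $\lambda$ contributes $s_\lambda/\prod_\square t\,h(\square)$ to the localisation of the unit class.
Its tangent weights are $\pm t\,h(\square)$, and $c_1(\OO^{[d]})$ restricts there to $-t\sum_\square c(\square)$.
By principal specialisation of Schur functions and the Cauchy identity, the left-hand side equals
\[
\sum_\lambda s_\lambda\prod_{\square\in\lambda}\frac{e^{t\,c(\square)/2}}{2\sinh(t\,h(\square)/2)}
=\exp\sum_{k\ge1}\frac{p_k}{2k\sinh(kt/2)}
=\exp\left(\sum_{k\ge1}\frac1{k^2}\,\nak_k\Big(\frac{kt/2}{\sinh(kt/2)}\Big)\right)|0\rangle.
\]
So $f_\lambda=0$ if $\lambda$ has more than one part, and $f_{(k)}=k^{-2}(1+k^2c_2/24+\cdots)$.
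On a K3 surface, $c_2=24\,\pt$ and the higher terms vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm : PT}]
Write $G=i_*\xi$.
Let $\II=\OO-\FF$ be the class of the universal complex, and let $\chi$ denote derived pushforward along $X$ or $D$.
Then $T^{\vir}=\chi(\OO_X)-\chi(\II,\II)$.
Serre duality and the relation $\OO_X-K_X=\OO_D$ give
\[
T^{\vir}+(T^{\vir})^\vee=\chi(\OO_D)-\chi(\II|_D,\II|_D),\qquad
\chi(\FF\otimes K_X)-\chi(\FF)=-\chi(\FF|_D).
\]
The class $\hat A$ is invariant under dualising, so $\hat A(T^{\vir})=\hat A\big(T^{\vir}+(T^{\vir})^\vee\big)^{1/2}$.
By Grothendieck--Riemann--Roch, the integrand of $\PT^G_\beta$ is thus a boundary descendant $\Theta$, with
\[
\Theta^{[d]}=\hat A(T_{D^{[d]}})^{1/2}\,e^{-c_1(\OO^{[d]})/2}\,e^{\xi^{[d]}}.
\]
Here $\xi^{[d]}$ is the divisor class induced by $\xi$.
Multiplication by it kills the vacuum and satisfies $[\xi^{[\bullet]},\nak_k(\alpha)]=k\,\nak_k(\xi\alpha)$.
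Lemmas~\ref{lem : PT cap} and~\ref{lem : Hilb} now give
\[
\PT^G_\beta=(-1)^d\,\mathsf{P}_\beta\left(\exp\Big(\sum_{k\ge1}\frac{\nak_k(w_k)}{k}\Big)|0\rangle\right),\qquad w_k=e^{k\xi}\Big(\frac1k+k\,\pt\Big).
\]
By \eqref{eqn : MNOP}, this is rational and equals \eqref{eqn : def F} with disconnected invariants in place of connected ones.
The disconnected series is the exponential of the connected one, so Proposition~\ref{prop : fivefold} yields the required identity.

It remains to check \eqref{eqn : MNOP} for complete intersections, which follows from \cite{PP17}.
There, every descendant insertion $\Theta$ for stable pairs is assigned a Gromov--Witten insertion $\overline\Theta$, compatibly with the degeneration formulas \cite[\S1]{PP17}.
The two resulting series are shown to be rational and to agree in the following cases: for a Fano complete intersection with insertions of even degree \cite[Theorem~1]{PP17}, and for a $\PP^1$-bundle over a K3 surface relative to a section \cite[\S3]{PP17}.

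Take $\Theta$ to be a boundary descendant.
By the proof of Lemma~\ref{lem : PT cap}, the component $(Y_0,D_\infty)$ imposes the boundary condition $\Theta^{[d]}$ on pairs on $(X,D)$.
By the second case, with insertion $\overline\Theta$ it imposes the matching condition on maps.
Degenerating the identity from the first case thus gives \eqref{eqn : MNOP} for the class $\Theta^{[d]}$.
These classes span $H^*(D^{[d]},\QQ)$ by \cite{LQW02}, so \eqref{eqn : MNOP} holds in general.
\end{proof}

\begin{remark}
As a check on signs, let $\beta$ be the class of a line on a cubic threefold, so that $d_\beta=2$.
Proposition~\ref{prop : fivefold} with $\xi=0$ gives $N_{1,\beta}=-\langle(1,1),(1,\pt)\rangle_{0,\beta}=-6$, since six lines pass through a general point.
On the other side, $P_1(X,\beta)$ is the Fano surface $S$ of lines, and the leading coefficient of $\PT^0_\beta$ is $-\chi(S,K_S)=-6$.
\end{remark}

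\end{document}
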